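\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\gen}{\mathrm{gen}}
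\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\ol}{\overline}
\newcommand{\bs}{\backslash}

\title{Twisted theta kernels for the Shimura--Waldspurger correspondence on $\Mp_{2n}$ and for Ibukiyama's correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The theta lift realizes the Shimura--Waldspurger correspondence between $\Mp_{2n}$ and $\SO_{2n+1}$ only when a central $L$-value is nonzero. For Ibukiyama's correspondences on holomorphic Siegel modular forms, this value and all its quadratic twists vanish. We replace the theta function by a Fourier coefficient of a residual Eisenstein series. We prove that, in every rank and over every number field, each cuspidal representation of $\Mp_{2n}$ or $\SO_{2n+1}$ with generic parameter is carried by such a kernel to the generic cuspidal representation of $\SO_{2n+1}$ with the same parameter. In particular, Ibukiyama's isomorphisms are given by integral operators.
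\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Ibukiyama \cite{ibuconj,iburef} conjectured Shimura type isomorphisms for vector valued Siegel cusp forms of degree 2, and Ishimoto \cite{ishi} proved them. In \cite{ishi2}, Ishimoto extended them to cusp forms generating large discrete series representations. Let $\calA_{k,j}$ be the space of level one forms on $\SO_5(\A_\Q)$ of this kind that is denoted there by $\calA_{\det^{-j-1}\Sym_{2j+2k-2}}(\SO_5)^{\mathrm{unr}}$.

\begin{theorem}[\cite{ishi,ishi2}]\label{old}
For $k\geq3$ and even $j\geq0$, there are linear isomorphisms preserving $L$-functions
\[
S_{\det^{j+3}\Sym_{2k-6}}(\Sp_4(\Z))\simeq S^+_{\det^{k-\frac12}\Sym_j}(\Gamma_0(4),(\tfrac{-1}{\cdot})),
\qquad
\calA_{k,j}\simeq S^+_{\det^{k-\frac12}\Sym_j}(\Gamma_0(4)).
\]
\end{theorem}

The proof compares two multiplicity formulae, and gives no way of passing from a form to its image. For odd $j$, the analogous isomorphisms are described in \cite{ishi2} by abstract theta lifts, and these are given by an integral when the global theta lift is nonzero. For even $j$, the global theta lift is always zero (Lemma \ref{nogo}).

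The same difficulty occurs in every rank. Gan and Ichino \cite{gi18} attach $A$-parameters $\phi$ to the discrete spectrum of $\Mp_{2n}$, and so relate it to that of $\SO_{2n+1}$. As they explain, the theta lift between these groups is obstructed by $L(\frac12,\phi)$, and they avoid it by going to the stable range. This raises a question: is there an automorphic kernel on $\SO_{2n+1}\times\Mp_{2n}$ which realizes the correspondence whatever the central value is?

We show that there is. Let $H$ be $\Mp_{2n}$ or the split group $\SO_{2n+1}$. Let $\tau$ be a cuspidal representation, with generic parameter $\sigma$, of a symplectic group or a split even orthogonal group respectively. In Section \ref{kernels} we form a residual representation with parameter $\sigma\boxtimes S_{2n+1}$. One of its Fourier coefficients is a function on $\SO_{2n+1}(\A)\times H(\A)$, which we call a twisted theta kernel. It defines a lift $\Theta_\tau$ from $H$ to $\SO_{2n+1}$. The classical theta kernel is the same construction for the trivial character $\sigma$ of $\GL_1$.

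\begin{theorem}[Theorems \ref{crit} and \ref{main}]\label{a1}
Let $\pi$ be a cuspidal representation of $H(\A)$ with generic parameter $\phi$.
\begin{enumerate}
\item The lift $\Theta_\tau(\pi)$ consists of cusp forms with parameter $\phi$. It contains the globally generic representation with parameter $\phi$ if and only if the Fourier--Jacobi (resp. Bessel) period is nonzero on $\tau\otimes\pi$.
\item For every $\pi$ there is such a $\tau$, on $\Sp_{2n+2}$ (resp. $\SO_{2n+2}$), for which this period is nonzero.
\end{enumerate}
\end{theorem}

There is no condition on $L(\frac12,\phi)$, on root numbers, or on the local components of $\pi$. According to the Gan--Gross--Prasad conjecture \cite{ggp}, the period is governed by $L(\frac12,\phi\times\sigma)$. Thus the quadratic twists of Waldspurger's theory are replaced by orthogonal twists of higher degree, among which a good one always exists.

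\begin{theorem}[Theorem \ref{ibu}]\label{a2}
For $k\geq3$ and even $j\geq0$, each of the three holomorphic spaces in Theorem \ref{old} is embedded in $\calA_{k,j}$, with $L$-functions preserved, by integration against a finite sum of twisted theta kernels. The isomorphisms of Theorem \ref{old} are given by these integral operators and their inverses.
\end{theorem}

The shape of the kernel is not new. Fourier coefficients of residual representations were used as kernels for endoscopic liftings by Ginzburg \cite{gin}, and Jiang \cite{jiang} formulated a general conjectural framework for them; see also \cite{gs}. Friedberg and Ginzburg \cite{fg1,fg2} use the same unipotent integration, with a theta representation of a higher cover as the residual representation, and study Whittaker coefficients of the resulting lift. Jiang and Zhang \cite{jz} use an auxiliary cusp form to construct non-generic members of a packet from their parameter by a twisted descent. As far as we know, what is new here is that the equal rank kernel preserves parameters and reaches every member of every packet with generic parameter.

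We do not prove an inner product formula or the irreducibility of $\Theta_\tau(\pi)$. The representation $\tau$ in Theorem \ref{a1} (2) is obtained from a Poincar\'e series and has auxiliary level.

Section \ref{review} collects the results that we quote. The kernels are defined in Section \ref{kernels}. The main theorems are stated in Section \ref{mainthm} and proved in Section \ref{pf}. Section \ref{relat} returns to Siegel modular forms.

\subsection*{Convention \& Notation}
Let $F$ be a number field, $\A$ its ring of adeles, and $\psi$ a nontrivial character of $F\bs\A$. Put $[G]=G(F)\bs G(\A)$. Cuspidal representations are irreducible and unitary, and are realized on smooth vectors. Representations of $\Mp_{2n}$ are genuine, and their parameters are taken relative to $\psi$. Parabolic induction and Jacquet modules are normalized. For a symplectic or quadratic space $X$, we write $G(X)$ for $\Sp(X)$ or $\SO(X)$. We write $S_d$ for the $d$-dimensional irreducible representation of $\SL_2(\C)$.

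\section{Review on $A$-parameters}\label{review}
Let $G$ be a split symplectic or special orthogonal group, or $\Mp_{2n}$. By \cite[Theorem 1.5.2]{art} and \cite[Theorem 1.1]{gi18}, a discrete automorphic representation of $G(\A)$ has an elliptic $A$-parameter $\bigoplus_i\phi_i\boxtimes S_{d_i}$, which gives its Satake parameters at almost all places. The parameter is called generic if all $d_i$ equal $1$. It is then a sum of distinct self-dual cuspidal representations of general linear groups. Like \cite{ishi,ishi2}, we take Arthur's classification for granted. We use the following facts, the first three for linear $G$.

\begin{enumerate}
\item[(A1)] The local components lie in the local $A$-packets \cite{art}. For a generic parameter, each of them embeds in a representation induced from a tempered one with exponents of absolute value $<\frac12$.
\item[(A2)] For generic $\phi$, the space $L^2_\phi(\SO_{2n+1})$ is multiplicity free, and has finitely many constituents of any given level \cite{art}. At most one constituent is globally generic \cite{js}. We call it $\pi_\phi^\gen$.
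\item[(A3)] All members of a $p$-adic $A$-packet have the infinitesimal parameter of the packet \cite{moe1}. The $L$-packet of a discrete parameter that is trivial on $\SL_2(\C)$ consists of supercuspidal representations \cite{moe2}.
\item[(A4)] Given generic $L$-parameters for a Bessel or Fourier--Jacobi pair of $p$-adic groups, some relevant pair of members of the two Vogan packets has a nonzero Bessel or Fourier--Jacobi functional \cite{mw12,ato}.
\end{enumerate}

\section{Twisted theta kernels}\label{kernels}
\subsection{Spaces and groups}\label{spaces}
Fix integers $n\geq1$ and $r>2n$. Put $m=r+1$ and $l=\lfloor r/2\rfloor$, so that
\begin{equation}\label{ineq}
r+1-n\geq l+2 .
\end{equation}
We treat two cases together.
\begin{itemize}
\item Case $\Mp$: $r$ is even, $W$ is a symplectic space of dimension $2n$, and $H=\Mp(W)$.
\item Case $\SO$: $r$ is odd, $W$ is a split quadratic space of dimension $2n+1$, and $H=\SO(W)$.
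\end{itemize}
Let $V$ have basis $v_1,\dots,v_{2n+1}$, and let $S$ have basis $e_1,\dots,e_r$. Give them bilinear forms whose nonzero values on these bases are
\[
(v_a,v_{2n+2-a})=(-1)^{n+1-a},\qquad (e_i,e_{r+1-i})=(-1)^ic,
\]
where $c\in F^\times$ is chosen below. The operators $f_V:v_a\mapsto v_{a+1}$ and $f_S:e_i\mapsto e_{i+1}$ lie in the corresponding Lie algebras. Put
\[
X=(V\otimes S)\oplus W,\qquad x_{a,i}=v_a\otimes e_i .
\]
Then $\SO(V)\times G(W)\subset G(X)$. We say that $x_{a,i}$ has \emph{level} $i$ and that $W$ has level $(r+1)/2$.

The $x_{a,i}$ and a Witt basis of $W$ form a basis of $X$. We write $q^*$ for the basis vector paired with $q$, and $Z[p,q]$ for the coefficient of $p$ in $Zq$. The root subgroup whose Lie algebra has $Z[p,q]\neq0$ is said to \emph{move $q$ to $p$}. It also moves $p^*$ to $q^*$.

Let $U\subset G(X)$ be the group of $u$ such that $u-1$ lowers the level. Let $U_1\subset U$ be the subgroup lowering it by at least $1$. The formula
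\[
\psi_U(\exp Z)=\psi(\tfrac12\tr(f_SZ))
\]
defines a character of $[U_1]$ fixed by $\SO(V)\times G(W)$. In case $\SO$ we have $U=U_1$. In case $\Mp$ we have $U/U_1=V\otimes W$, and $U$ maps onto a Heisenberg group of this space. The commutator pairing is proportional to the tensor product form, and we choose $c$ so that the two agree. Let $N_V\subset \SO(V)$ be the unipotent group lowering the index $a$, with the generic character $\psi_V(\exp Z)=\psi(\frac12\tr(f_VZ))$.

For $1\leq a\leq n$, the \emph{$a$-th hook} is the sequence of $m$ vectors
\[
x_{a,1},\ x_{a,2},\ \dots,\ x_{a,r+1-a},\ x_{a+1,r+1-a},\ \dots,\ x_{a+1,r}.
\]
Write the hooks one after another as $p_1,\dots,p_M$, where $M=nm$. They span an isotropic subspace. The orthogonal complement of all $p_\nu$ and $p_\nu^*$ is
\[
Y=W\oplus\langle x_{n+1,i}\mid n<i\leq r-n\rangle .
\]
In case $\SO$ we choose $c$ so that $Y$ is split. Thus $G(Y)$ is $\Sp_{m-1}$ or $\SO_m$, and its $A$-parameters are orthogonal of degree $m$.

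\subsection{Fourier coefficients along a flag}
The following notation applies to any sequence $p_1,p_2,\dots$ of basis vectors spanning an isotropic subspace. Let $X_\nu$ be the orthogonal complement of the $p_i$ and $p_i^*$ with $i\leq\nu$. Let
\[
Q_\nu=\{g\in G(X)\mid gp_i-p_i\in\langle p_1,\dots,p_{i-1}\rangle\text{ for }i\leq\nu\}=N_\nu\rtimes G(X_\nu),
\]
where $N_\nu$ is the unipotent radical. Then $N_\nu=N_{\nu-1}\rtimes Z_\nu$, where $Z_\nu$ is the unipotent radical of the stabilizer of $p_\nu$ in $G(X_{\nu-1})$. Let $C_\nu\subset Z_\nu$ be the subgroup moving $p_\nu^*$ to $p_\nu$, which is trivial in case $\SO$. The characters of $Z_\nu/C_\nu$ are $z\mapsto\psi(z[p_\nu,\eta])$ with $\eta\in X_\nu$. Put
\[
\psi_\nu(u)=\psi\Bigl(\sum_{i\leq\nu,\ m\nmid i}u[p_i,p_{i+1}]\Bigr)\qquad(u\in N_\nu).
\]

Let $v$ be a finite place of odd residue characteristic. Let $\chi_1,\dots,\chi_{\lfloor m/2\rfloor}$ be unramified characters of $F_v^\times$ with exponents of absolute value $<\frac12$. Let $I_n$ be the representation of $G(X)(F_v)$ induced from the character $\bigotimes_i\chi_i\circ\det$ of the Levi subgroup
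\[
\GL_{2n+1}^{\,l}\times\Sp_{2n}\quad\text{(case $\Mp$)},\qquad \GL_{2n+1}^{\,l+1}\quad\text{(case $\SO$)}.
\]
In case $\SO$ we allow either conjugacy class of such Levi subgroups.

\begin{lemma}\label{van}
Let $E$ be a subquotient of $I_n$.
\begin{enumerate}
\item Grade $\mathfrak g=\operatorname{Lie}G(X)$ by a cocharacter. Let $f\in\mathfrak g(-2)$ be such that $\operatorname{ad}f$ is injective on $\mathfrak g(1)$ and $f^m\neq0$ on $X$. Then $E$ has no coinvariants for the character $\exp Z\mapsto\psi(\frac12\tr(fZ))$ of $\exp\mathfrak g(\geq2)$.
\item Let $d\in\{1,\dots,m\}$ be congruent to $\nu$ modulo $m$, and consider the action of $Z_\nu$ on $E_{N_{\nu-1},\psi_{\nu-1}}$. If $d\geq l+1$, then $C_\nu$ acts trivially and only isotropic $\eta$ occur. If $d=m$, then $Z_\nu$ acts trivially.
\end{enumerate}
\end{lemma}
\begin{proof}
The parabolic subgroup defining $I_n$ stabilizes a flag with $m$ graded pieces. Hence every element $f$ in the closure of its Richardson orbit has $f^m=0$. This closure is the wave front set of $I_n$. So (1) is the vanishing theorem for degenerate Whittaker models \cite{mw87}.

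For (2), suppose first that a nontrivial character of $C_\nu$ occurs. Give $p_i$ the weight $2(\nu-i)+1$ and $X_\nu$ the weight $0$. The resulting character comes from an $f$ with a Jordan block of size $2d>m$, contrary to (1). For a character $\eta\neq0$, give $p_i$ the weight $2(\nu+1-i)$. Then $f^d\neq0$, and $f^{2d}\neq0$ if $\eta$ is anisotropic. Apply (1) again.
\end{proof}

For an automorphic form $\xi$ on $G(X)(\A)$ and the sequence of hooks, put
\[
\xi_\nu(g)=\int_{[N_\nu]}\xi(ug)\ol{\psi_\nu}(u)\,du .
\]
Thus $\xi_M$ is the constant term along the parabolic subgroup $P$ with Levi subgroup $\GL_m^n\times G(Y)$, followed by the Whittaker coefficient on $\GL_m^n$.

\subsection{The residual representation}
Let $\tau$ be a cuspidal representation of $G(Y)(\A)$ with generic parameter $\sigma=\sigma_1\oplus\dots\oplus\sigma_b$. The next construction is a standard one; compare \cite{jlz}.

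\begin{proposition}\label{res}
There is an irreducible square-integrable automorphic representation $\calE_\tau$ of $G(X)(\A)$ with the following properties.
\begin{enumerate}
\item For almost all $v$, the local component $\calE_{\tau,v}$ is a subquotient of some $I_n$.
\item For $\xi\in\calE_\tau$, the restrictions of $\xi_M$ to $G(Y)(\A)$ lie in $\tau$, and they are not all zero.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider the Eisenstein series $E(f,s)$ with cuspidal datum
\[
\bigotimes_{a=1}^n\bigotimes_{i=1}^b\sigma_i|\det|^{s_{a,i}}\otimes\tau
\]
near the point $s^0$ with $s^0_{a,i}=n+1-a$. Its singularities are those of the intertwining operators $M(w,s)$ \cite{mw95}, and these are products of rank one operators.

A rank one operator whose argument at $s^0$ is $0$ is holomorphic there, being on the unitary axis. The other arguments $z$ are integers $\geq1$ at $s^0$. For them the local integrals converge, by (A1) and the bound for $\sigma_{i,v}$ in \cite{jsh}. The unramified places contribute the partial $L$-functions
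\[
\frac{L^\Sigma(z,\sigma_i\times\sigma_{i'})}{L^\Sigma(z+1,\sigma_i\times\sigma_{i'})}
\qquad\text{or}\qquad
\frac{L^\Sigma(z,\sigma_i\times\sigma)\,L^\Sigma(2z,\sigma_i,\wedge^2)}{L^\Sigma(z+1,\sigma_i\times\sigma)\,L^\Sigma(2z+1,\sigma_i,\wedge^2)} .
\]
By \cite{jsh,sha}, these have no zeros near $s^0$. Their only poles are simple ones along the $nb$ hyperplanes
\[
s_{a,i}-s_{a+1,i}=1\quad(a<n),\qquad s_{n,i}=1 .
\]
Multiply $E(f,s)$ and $M(w,s)$ by the equations of these hyperplanes and evaluate at $s^0$. Call the results $E^*(f)$ and $M^*(w)$.

The operator $M^*(w)$ is zero unless $w$ makes all $nb$ corresponding roots negative. These roots form a basis, and $s^0$ is a combination of them with positive coefficients. So every cuspidal exponent $ws^0$ of $E^*(f)$ lies in the open negative cone, and $E^*(f)$ is square-integrable by Langlands' criterion.

Such a $w$ also changes the sign of every $s_{a,i}$. In case $\SO$ this is an even number $nm$ of sign changes on the maximal torus. Hence $w\tau=\tau$ in both cases, and the constant term of $E^*(f)$ along $P$ lies in $\tau$ as a function on $G(Y)(\A)$.

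In this constant term, the central exponent $(-n,\dots,-1)$ of $\GL_m^n$ comes from a single $w$, namely the one preserving each factor $\GL_m$. This $M^*(w)$ is nonzero, because all $nb$ poles occur in it and its local factors are convergent intertwining integrals. The corresponding term generates
\[
\sigma|\det|^{-n}\otimes\dots\otimes\sigma|\det|^{-1}\otimes\tau,
\]
where $\sigma$ is realized by unitary Eisenstein series on $\GL_m$. These are globally generic, so $E^*(f)_M\neq0$ for some $f$.

Let $\calE_\tau$ be an irreducible summand of the space generated by the $E^*(f)$ on which $\xi\mapsto\xi_M$ is nonzero. Then (2) holds. For almost all $v$, the Satake parameter of $\calE_{\tau,v}$ is $\sigma_v\otimes S_{2n+1}$. This is also that of $I_n$, if $\sigma_v$ is the sum of the $\chi_i^{\pm1}$ and, in case $\Mp$, the trivial character. This proves (1).
\end{proof}

\subsection{Kernels and periods}
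In case $\Mp$, let $\omega$ be the Weil representation of $U\rtimes(\SO(V)\times H)$ on which $U_1$ acts by $\psi_U$. For $\Phi\in\omega$, let $\theta_\Phi$ be its theta function. In case $\SO$, let $\omega$ and $\theta_\Phi$ be the character $\psi_U$.

\begin{definition}
For $\xi\in\calE_\tau$ and $\Phi\in\omega$, the twisted theta kernel is
\[
K(g,h)=\int_{[U]}\xi(ugh)\,\ol{\theta_\Phi(ugh)}\,du,\qquad g\in\SO(V)(\A),\ h\in H(\A).
\]
For a cusp form $\varphi$ on $H(\A)$, put
\[
I_K(\varphi)(g)=\int_{[G(W)]}K(g,h)\varphi(h)\,dh .
\]
For a cuspidal representation $\pi$ of $H(\A)$, let $\Theta_\tau(\pi)$ be the span of the $I_K(\varphi)$ with $\varphi\in\pi$. Here $\xi$, $\Phi$, $\varphi$ are taken finite under maximal compact subgroups of $\SO(V)$ and $H$.
\end{definition}

The kernel has uniform moderate growth, so $I_K(\varphi)$ converges and has uniform moderate growth.

Put $U_Y=U\cap G(Y)$ and $J=U_Y\rtimes G(W)$. In case $\SO$, let $\theta^Y$ be the restriction of $\psi_U$ to $U_Y$. In case $\Mp$, the group $U_Y$ maps onto the Heisenberg group of $v_{n+1}\otimes W$, and we let $\theta^Y$ run over its theta functions. Let $\calB(\pi)$ be the span of the functions $\beta=\ol{\theta^Y}\varphi$ on $[J]$ with $\varphi\in\pi$. The Fourier--Jacobi (resp. Bessel) period is
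\[
\calP(\varphi_\tau,\beta)=\int_{[J]}\varphi_\tau(x)\beta(x)\,dx,\qquad \varphi_\tau\in\tau,\ \beta\in\calB(\pi).
\]

\section{Main theorems on twisted theta lifts}\label{mainthm}
Let $\pi$ be a cuspidal representation of $H(\A)$ with generic parameter $\phi$. We identify $\SO(V)$ with $\SO_{2n+1}$.

\begin{theorem}\label{crit}
Let $r>2n$, and let $\tau$ be a cuspidal representation of $G(Y)(\A)$ with generic parameter. Then $\Theta_\tau(\pi)$ consists of cusp forms in $L^2_\phi(\SO_{2n+1})$. It contains $\pi_\phi^\gen$ if and only if $\calP$ is nonzero on $\tau\otimes\calB(\pi)$.
\end{theorem}

\begin{theorem}\label{main}
Let $r=2n+2$ in case $\Mp$ and $r=2n+1$ in case $\SO$. For every $\pi$ there is a cuspidal representation $\tau$ of $\Sp_{2n+2}(\A)$, resp. $\SO_{2n+2}(\A)$, with generic parameter such that $\Theta_\tau(\pi)$ contains $\pi_\phi^\gen$.
\end{theorem}

\begin{theorem}\label{finite}
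Let $\pi_1,\dots,\pi_N$ be pairwise inequivalent cuspidal representations of $H(\A)$ with generic parameters $\phi_1,\dots,\phi_N$. Let $0\neq\varphi_i\in\pi_i$ and $\varphi_i'\in\pi_{\phi_i}^\gen$ be finite under the maximal compact subgroups. Then there is a finite sum $K$ of twisted theta kernels with $I_K(\varphi_i)=\varphi_i'$ for all $i$.
\end{theorem}

\section{Proofs of the theorems}\label{pf}
\subsection{The Whittaker coefficient of the lift}\label{whit}
\begin{proposition}\label{wh}
The $\psi_V$-Whittaker coefficient is nonzero on $\Theta_\tau(\pi)$ if and only if $\calP$ is nonzero on $\tau\otimes\calB(\pi)$.
\end{proposition}

All the integrals below are continuous in the data, so we may use arbitrary smooth vectors.

In case $\SO$, put $U^0=U$. In case $\Mp$, let $U^0\subset U$ be the preimage of $\langle v_1,\dots,v_{n+1}\rangle\otimes W$. It maps onto the Heisenberg group of $v_{n+1}\otimes W$, so $\theta^Y$ extends to $U^0$. In both cases, $U^0$ contains the root subgroups that move
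\begin{equation}\label{Wroots}
W\text{ to }x_{a,i}\quad(a\leq n+1,\ i\leq l),\qquad\text{and}\qquad x_{a,i}\text{ to }W\quad(i\geq l+2).
\end{equation}
Put $L=U^0N_VG(W)$. Extend $\beta\in\calB(\pi)$ to $[L]$ by
\[
\beta(uu'h)=\ol{\theta^Y(uh)}\,\ol{\psi_V}(u')\,\varphi(h),\qquad u\in U^0(\A),\ u'\in N_V(\A),
\]
and put $P_0(\xi,\beta)=\int_{[L]}\xi\beta$.

In case $\SO$, this is the Whittaker coefficient of $I_K(\varphi)$. In case $\Mp$, realize $\omega$ on Schwartz functions $\Phi$ of $z\in(\langle v_{n+2},\dots,v_{2n+1}\rangle\otimes W)(\A)$ with values in the Weil representation of $W$. Unfolding the theta series writes the Whittaker coefficient as
\[
\int P_0(z\xi,\beta_z)\,dz,
\]
where $\beta_z$ is formed with the theta function of $\Phi(z)$. We may let $\Phi$ concentrate at $z=0$. Hence in both cases the Whittaker coefficient vanishes on $\Theta_\tau(\pi)$ if and only if $P_0$ vanishes identically.

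We now move along the hooks, one vector at a time. Put $L_\nu=L\cap Q_\nu$ for $\nu\leq M$, and $L_{M+1}=L_M$. Note that $L_1=L$.

\begin{lemma}\label{compat}
For $u\in(L\cap N_M)(\A)$ we have $\beta(ux)=\ol{\psi_M}(u)\beta(x)$. Moreover $L_M=(L\cap N_M)\rtimes J$.
\end{lemma}
\begin{proof}
Write an element of $\operatorname{Lie}L$ as $Z=Z_U+Z_V+Z_W$. The operator $Z_V$ changes the index $a$, so it does not contribute to the $Y$-block of $Z$. Hence this block lies in $\operatorname{Lie}J$. Since $J\subset L$, the second assertion follows.

If $Z\in\operatorname{Lie}N_M$, its $Y$-block is zero. So $\exp Z$ acts on $\beta$ through the conjugate of
\[
\psi\bigl(\tfrac12\tr(f_SZ_U)+\tfrac12\tr(f_VZ_V)\bigr).
\]
The first term is $\frac12\sum_{a,i}Z[x_{a,i},x_{a,i+1}]$. The entries in this sum are of four kinds.
\begin{itemize}
\item Entries joining consecutive vectors of a hook, and their duals. Dual entries are equal.
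\item The entries $Z[x_{a,r+1-a},x_{a,r+2-a}]$ for $2\leq a\leq n+1$. They vanish, because $x_{a,r+2-a}$ lies in hook $a-1$ and $x_{a,r+1-a}$ does not precede it.
\item The duals of the entries just listed, which also vanish.
\item Entries of the $Y$-block, which vanish.
\end{itemize}
The second term is $\sum_{a\leq n}Z_V[v_a,v_{a+1}]$. Since $Z_U$ lowers the level, it equals $\sum_{a\leq n}Z[x_{a,r+1-a},x_{a+1,r+1-a}]$. These are the corners of the hooks. The two terms together give $\psi_M$.
\end{proof}

Suppose that $m\nmid\nu$. Write $p=p_\nu$ and $p^+=p_{\nu+1}$, and let $i$ be the level of $p^+$. Let $X_\nu^-\subset X_\nu$ be spanned by the $x_{b,i'}\in X_\nu$ with $i'<i$, together with $W$ if $i\geq l+2$.

\begin{lemma}\label{orbit}
\begin{enumerate}
\item If $\eta\in X_\nu$ satisfies $Z[p,\eta-p^+]=0$ for all $Z\in\operatorname{Lie}(L\cap N_\nu)$, then $\eta\in p^++X_\nu^-$.
\item The root subgroups moving $p^+$ into $X_\nu^-$ lie in $L_\nu$. They generate a unipotent group acting simply transitively on the isotropic vectors of $p^++X_\nu^-$. If $i\leq l+1$, all vectors of $p^++X_\nu^-$ are isotropic.
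\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose first that $p$ has level $i-1$. Then $U^0\cap N_\nu$ moves to $p$ each $x_{b,i'}\in X_\nu$ with $i'\geq i$. By \eqref{Wroots} it also moves $W$ to $p$ if $i\leq l+1$. This gives the claim.

Suppose next that $p=x_{a,i}$ and $p^+=x_{a+1,i}$ form a corner. Then $i\geq l+2$ by \eqref{ineq}, and $U^0$ takes care of the levels $i'>i$. At this point the vectors $p_1,\dots,p_\nu$ are exactly the $x_{a',i'}$ with $a'\leq a$. So the basis vectors $x_{b,i}$ of $X_\nu$ are those with $a<b<2n+2-a$. For each such $b$, the root subgroup of $N_V$ moving $v_b$ to $v_a$ lies in $N_\nu$. On $X_\nu$, its row $Z[p,\cdot]$ is the coordinate at $x_{b,i}$. This takes care of the level $i$.

(2) These root subgroups lie in $U^0\cap G(X_\nu)$, by \eqref{Wroots}. They also lie in the unipotent radical of the stabilizer of $(p^+)^*$ in $G(X_\nu)$. This radical acts simply transitively on the isotropic vectors with $p^+$-coordinate $1$. If $X_\nu^-$ does not contain $(p^+)^*$, then $i\leq(r+1)/2$ and $Fp^++X_\nu^-$ is totally isotropic. In case $\SO$ this happens exactly when $i\leq l+1$, and in case $\Mp$ every vector is isotropic. The assertions follow.
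\end{proof}

\begin{proof}[Proof of Proposition \ref{wh}]
Put
\[
P_\nu(\xi,\beta)=\int_{[L_{\nu+1}]}\xi_\nu(x)\beta(x)\,dx\qquad(0\leq\nu\leq M).
\]
We show that $P_{\nu-1}$ vanishes identically if and only if $P_\nu$ does. Lemma \ref{van}, applied at one place, gives the vanishing of the corresponding global Fourier coefficients of $\calE_\tau$.

Suppose that $\nu=am$. Then $\xi_{\nu-1}=\xi_\nu$ by Lemma \ref{van} (2). If $a<n$, then $p_{\nu+1}=x_{a+1,1}$, and $L$ fixes this vector modulo $\langle x_{1,1},\dots,x_{a,1}\rangle$. So $L_{\nu+1}=L_\nu$, and $P_{\nu-1}=P_\nu$.

Suppose that $m\nmid\nu$, and expand $\xi_{\nu-1}$ along $Z_\nu$. The position $d$ of $p$ in its hook is at least the level of $p$.
\begin{itemize}
\item If $p$ has level $\leq l$, then $C_\nu\subset L$, and $\beta$ is invariant under $C_\nu(\A)$ by Lemma \ref{compat}.
\item If $p$ has level $\geq l+1$, then Lemma \ref{van} (2) shows that $\xi_{\nu-1}$ is invariant under $C_\nu(\A)$ and that only isotropic $\eta$ occur.
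\end{itemize}
In either case we may replace $\xi_{\nu-1}$ by the sum of its Fourier coefficients indexed by $\eta\in X_\nu(F)$. Integrate over $[L\cap N_\nu]$. By Lemmas \ref{compat} and \ref{orbit}, the surviving $\eta$ form the $L_\nu(F)$-orbit of $p^+$. The stabilizer of $p^+$ is $L_{\nu+1}$, and the coefficient at $p^+$ is $\xi_\nu$. Hence
\begin{equation}\label{unfold}
P_{\nu-1}(\xi,\beta)=\int_{L_{\nu+1}(\A)\bs L_\nu(\A)}P_\nu(y\xi,y\beta)\,dy .
\end{equation}
This converges absolutely, since the sum of the absolute values of the Fourier coefficients has moderate growth and $\beta$ is rapidly decreasing. So $P_\nu=0$ implies $P_{\nu-1}=0$.

Conversely, convolve $\xi$ with a Schwartz function $\alpha$ on a set of representatives for $(Z_\nu/C_\nu)(\A)$. This multiplies the integrand of \eqref{unfold} by $\hat\alpha(y^{-1}p^+)$. By Lemma \ref{orbit} (2), the map $y\mapsto y^{-1}p^+$ is a closed embedding of $L_{\nu+1}(\A)\bs L_\nu(\A)$ in $X_\nu(\A)$. Letting $\hat\alpha$ concentrate at $p^+$, we see that $P_{\nu-1}=0$ implies $P_\nu=0$.

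Finally, Lemma \ref{compat} gives $P_M(\xi,\beta)=\calP(\xi_M|_{G(Y)(\A)},\beta)$. By Proposition \ref{res} (2), these restrictions form a nonzero invariant subspace of $\tau$, which is therefore dense. So $P_M=0$ if and only if $\calP=0$.
\end{proof}

\subsection{The unramified correspondence}
In this subsection all groups are taken over $F_v$, where $v$ is finite of odd residue characteristic and all data are unramified. For a subquotient $E$ of $I_n$, put $\calJ(E)=(E\otimes\ol\omega)_U$. This is a representation of $\SO(V)\times H$. The definition makes sense for $n=0$ as well. We compute a Jacquet module of $\calJ(E)$, in the spirit of Kudla's filtration \cite{kud}.

Write $W=F_vw\oplus W'\oplus F_vw^*$ and $V=F_vv_1\oplus V'\oplus F_vv_{2n+1}$. Let $H'$ be the group attached to $W'$, and put $X'=(V'\otimes S)\oplus W'$. Let $P_w\subset H$ and $P_1\subset\SO(V)$ be the stabilizers of the lines of $w$ and $v_1$. In case $\Mp$, let $\chi_\psi$ be the usual genuine character of the cover of $\GL_1$. In case $\SO$, put $\chi_\psi=1$.

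\begin{lemma}\label{jac}
There is a subquotient $E'$ of $I_{n-1}$ such that the Jacquet module of $\calJ(E)$ along $P_w$, twisted by $\chi_\psi$, has a submodule $\calJ^{\mathrm{op}}$ with the following properties.
\begin{enumerate}
\item On the quotient, $\GL_1$ acts with generalized eigencharacters among $\chi_i^{\pm1}|\cdot|^{1/2}$ and $|\cdot|^{1/2}$.
\item $\calJ^{\mathrm{op}}$ is the unnormalized compact induction to $\GL_1\times\SO(V)$, from the subgroup $\{(t,g)\mid gv_1=tv_1\}$, of $|t|^{n-1/2}\otimes\calJ(E')$. The unipotent radical of $P_1$ acts trivially on the inducing space.
\end{enumerate}
\end{lemma}
\begin{proof}
For a unipotent group $R$, we normalize twisted $R$-coinvariants by $\delta_R^{-1/2}$. By the Stone--von Neumann theorem, normalized coinvariants are unchanged when a subgroup is exchanged for a subgroup dual to it under the commutator pairing (root exchange, \cite{grs}). They are also unchanged when one passes to a polarization of a Heisenberg group. Both isomorphisms are equivariant for the normalizer of the data.

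\emph{Step 1.} The Jacquet module is the space of coinvariants of $E\otimes\ol\omega$ under $UN_w$, where $N_w$ is the unipotent radical of $P_w$. In case $\Mp$, polarize along $V\otimes w$. This removes the subgroup moving $w$ to level $l$, replaces $\omega$ by the Weil representation of $V\otimes W'$, and produces the factor $\ol{\chi_\psi}$.

In both cases our group now moves $w$ to the levels $\leq i$, and moves the levels $\geq i+2$ to $w$. Here $i=l-1$ in case $\Mp$ and $i=l$ in case $\SO$. Under $\psi_U$, the subgroup moving $w$ to level $i$ is dual to the subgroup moving level $i+1$ to $w$. Exchange them, and repeat with $i-1,\dots,1$.

Use the flag notation for the sequence
\[
p_1=w,\quad p_2=x_{1,1},\quad\dots,\quad p_m=x_{1,r}.
\]
We have arrived at the group $Z^0\rtimes(U\cap G(X_1))$, where $Z^0\subset Z_1$ is the subgroup fixing $V\otimes e_1$. The character is trivial on $Z^0$.

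\emph{Step 2.} The vector group $Z_1/Z^0$ acts on the coinvariants. So they are the compactly supported sections of a sheaf on its dual $V\otimes e_1$ \cite{bz}. Each stalk is the space of normalized coinvariants under $Z_1\rtimes(U\cap G(X_1))$, twisted by $\delta_{Z_1/Z^0}^{1/2}=|t|^{n+1/2}$.

The exponents of the Jacquet module of $I_n$ along $Z_1$ are among $\chi_i^{\pm1}|\cdot|^{-n}$ and $|\cdot|^{-n}$. So the stalk at $0$ has property (1).

For the stalk at $\eta\otimes e_1$, grade $X$ by the level, with $w$ moved to level $0$ and $w^*$ to level $r+1$. The character comes from the nilpotent element $f$ which extends $f_S$ and sends $w$ to $\eta\otimes e_1$. The vector $f^mw$ is a nonzero multiple of $(\eta,\eta)w^*$. By Lemma \ref{van} (1), the stalk vanishes for anisotropic $\eta$.

The nonzero isotropic vectors form the orbit of $v_1$. Let $\calJ^{\mathrm{op}}$ be the space of sections supported on this orbit. It remains to compute the stalk at $v_1\otimes e_1$.

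\emph{Step 3.} In case $\Mp$, polarize along $v_1\otimes W'$. Now expand successively along $Z_2,\dots,Z_m$. For $p=x_{1,i}$ with $i<r$, the first case of Lemma \ref{orbit} applies with the same proof. Together with Lemma \ref{van} (2), it shows that only the orbit of $p^+=x_{1,i+1}$ contributes. So the coinvariants are those of the stalk at $p^+$ under the stabilizer of $p^+$.

The roots of $Z_{i+1}$ that are added in this step are dual to the tangent space of the orbit, with one exception when $i\geq l+1$. The exception is $C_{i+1}$ in case $\Mp$, and the subgroup moving $(p^+)^*$ to $p$ in case $\SO$. The element $t$ acts by the scalar $t$ on $p_1,\dots,p_m$, hence by $t^2$ on the exceptional root. So each of these $r-1-l$ steps contributes a factor $|t|$ to the normalized action, and the other steps contribute nothing.

At the last step $Z_m$ acts trivially, by Lemma \ref{van} (2). Adding it contributes $\delta_{Z_m}^{1/2}$. This is $|t|^{(m(2n-1)+1)/2}$ in case $\Mp$ and $|t|^{m(2n-1)/2}$ in case $\SO$. In both cases the factors of Step 3 multiply to $|t|^{mn-1}$.

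The stalk is therefore $|t|^{n+1/2}|t|^{mn-1}\otimes\calJ(E')$. Here $E'$ is obtained by taking the Jacquet module of $E$ for $\GL_m\times G(X')$ and then Whittaker coinvariants on $\GL_m$. The unipotent radical of $P_1$ lies in $N_m$. It acts trivially, since $\psi_m$ is trivial on it and it acts trivially on the remaining Weil representation of $V'\otimes W'$.

\emph{Step 4.} Apply the geometric lemma \cite{bz} to $I_n$. In each term, the representation of $\GL_m$ is induced from characters. Each $\GL_{2n+1}$ contributes two blocks, and in case $\Mp$ the group $\Sp_{2n}$ contributes one. The term is generic only if all blocks have size at most $1$. As there are $m$ blocks, all must have size exactly $1$. So exactly one term survives. Its characters are the $\chi_i^{\pm1}|\cdot|^{-n}$ and, in case $\Mp$, also $|\cdot|^{-n}$. Its component on $G(X')$ is $I_{n-1}$.

By exactness, $E'$ is a subquotient of $I_{n-1}$, on which $t$ acts by $|t|^{-mn}$. The total character is $|t|^{n-1/2}$, which proves (2).
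\end{proof}

\begin{proposition}\label{unr}
Let $\pi_v$ be an irreducible unramified representation of $H$. The spherical Hecke algebra of $\SO(V)$ acts on the spherical vectors of $(\calJ(E)\otimes\pi_v)_{G(W)}$ by the character with the Satake parameter of $\pi_v$.
\end{proposition}
\begin{proof}
The representation $\pi_v$ is a quotient of a principal series $\Ind(\mu_1\chi_\psi,\dots,\mu_n\chi_\psi)$ in which all $\mu_i$ have exponent $\geq0$. By Frobenius reciprocity, the coinvariants of $\calJ(E)$ against this principal series can be computed from the Jacquet module along $P_w$.

The characters in Lemma \ref{jac} (1) have exponent $>0$, so none of them is $\mu_1^{-1}$. Hence the quotient in that lemma does not contribute. Since $\delta_{P_1}^{1/2}=|t|^{n-1/2}$, the coinvariants are a quotient of
\[
\Ind_{P_1}^{\SO(V)}\Bigl(\mu_1\otimes\bigl(\calJ(E')\otimes\Ind(\mu_2\chi_\psi,\dots,\mu_n\chi_\psi)\bigr)_{G(W')}\Bigr).
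\]
By induction on $n$, they are a quotient of a direct sum of copies of the principal series $\Ind(\mu_1,\dots,\mu_n)$ of $\SO(V)$.
\end{proof}

\subsection{Cuspidality}
\begin{lemma}\label{cusp}
Let $f$ be a smooth function of uniform moderate growth on $[\SO_{2n+1}]$. Suppose that, outside a finite set $\Sigma$ of places, $f$ is a spherical Hecke eigenfunction with the Satake parameters of a generic elliptic parameter $\phi$. Then $f$ is cuspidal.
\end{lemma}
\begin{proof}
Suppose not. Let $R$ be a proper parabolic subgroup, minimal among those with $f_R\neq0$, and let $M_R$ be its Levi subgroup. Let $A\simeq\R^e$ be the positive part of the split center of $M_R$. After translating $f$ at the places in $\Sigma$, we can find a cuspidal representation $\rho$ of $M_R(\A)$ and a vector $\varphi\in\rho$, spherical outside $\Sigma$, such that
\[
D(a)=\delta_R(a)^{-1/2}\int_{M_R(F)\bs M_R(\A)^1}f_R(ax)\ol{\varphi(x)}\,dx
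\]
is a nonzero continuous function on $A$.

For $v\notin\Sigma$, the spherical Hecke algebra of $M_R(F_v)$ is a finite module over that of $\SO_{2n+1}(F_v)$. It contains the translations by the center of $M_R(F_v)$. These act on $D$, up to scalars, as translations by $(\log q_v)\Z^e$. Using two places of different residue characteristics, we see that the translates of $D$ by a dense subgroup of $A$ span a finite-dimensional space. So $D$ is an exponential polynomial.

Let $\lambda$ be an exponent of $D$. Then the representation induced from $\rho_\lambda$ has the Satake parameters of $\phi$ outside $\Sigma$. Transfer the orthogonal factor of $\rho$ to a general linear group by \cite{art}. By \cite{jsh}, the isobaric representation $\phi$ then contains $\rho_1\oplus\rho_1^\vee$ for some cuspidal $\rho_1$. This is impossible, because the summands of $\phi$ are self-dual and distinct.
\end{proof}

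\subsection{The choice of $\tau$}
Let $r$ be as in Theorem \ref{main}. Then $J$ is the stabilizer in $G(Y)$ of the vector $y_0=x_{n+1,n+1}$. The following argument with Poincar\'e series is adapted from \cite{psp}.

\begin{proposition}\label{poin}
If $\pi$ has a generic parameter, there is a cuspidal representation $\tau$ of $G(Y)(\A)$ with generic parameter such that $\calP$ is nonzero on $\tau\otimes\calB(\pi)$.
\end{proposition}
\begin{proof}
Choose a finite place $v$ of odd residue characteristic at which $\pi_v$ is unramified with parameter $\phi_v$. This parameter is generic, since its exponents are $<\frac12$ in absolute value. It is a sum of characters, so its component group is trivial and its Vogan packet is $\{\pi_v\}$.

Choose a discrete $L$-parameter of $G(Y)(F_v)$ that is trivial on $\SL_2(\C)$. For odd $m$, take a sum of $l$ distinct irreducible dihedral representations and the product of their determinants. For even $m$, take a sum of $m/2\geq2$ distinct irreducible dihedral representations whose determinants have trivial product. By (A3) and (A4), its packet contains a supercuspidal representation $\tau_0$ of $G(Y)(F_v)$ with
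\begin{equation}\label{hom}
\Hom_{J(F_v)}(\tau_0\otimes\calB(\pi)_v,\C)\neq0 .
\end{equation}

For $f=\bigotimes_uf_u\in C_c^\infty(G(Y)(\A))$ and a factorizable $\beta\in\calB(\pi)$, put
\[
\mathfrak p(g)=\sum_{\gamma\in J(F)\bs G(Y)(F)}\int_{J(\A)}f(x^{-1}\gamma g)\ol{\beta(x)}\,dx .
\]
This function is bounded, because $\beta$ is rapidly decreasing on $[J]$. We take for $f_v$ a matrix coefficient of $\tau_0$. Then $\mathfrak p$ is cuspidal and $\tau_0$-isotypic at $v$. For every cusp form $\varphi$, unfolding gives
\begin{equation}\label{adj}
\int_{[G(Y)]}\varphi\,\ol{\mathfrak p}=\calP(R(\ol f)\varphi,\beta).
\end{equation}

We claim that $\mathfrak p\neq0$ for suitable data. By \eqref{hom} and Frobenius reciprocity, $\tau_0$ is a quotient of the compact induction of $\ol{\calB(\pi)_v}$ from $J(F_v)$. Being supercuspidal, it is a direct summand. So we can choose $f_v$ and $\beta_v$ such that
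\[
\int_{J(F_v)}f_v(x^{-1})\,\ol{x\beta_v}\,dx\neq0 .
\]
At the other places the same holds when $f_u$ is an approximate identity, or the unit of the spherical Hecke algebra. Then the term $\gamma=1$ of $\mathfrak p(g)$ is nonzero at some $g=g_0\in J(\A)$.

A nonzero term of $\mathfrak p(g_0)$ requires that $\gamma^{-1}y_0\in Y(F)$ lie in the compact set $g_0(\operatorname{supp}f)^{-1}y_0$. So there are finitely many such terms. At one finite place $u\neq v$, let $f_u$ be the characteristic function of a small compact open subgroup. Shrinking this subgroup multiplies the term $\gamma=1$ by a positive constant, and eventually removes every term with $\gamma^{-1}y_0\neq y_0$. This proves the claim.

Let $\tau$ be a cuspidal representation that is not orthogonal to $\mathfrak p$. Then $\tau_v\simeq\tau_0$, and $\calP$ is nonzero on $\tau\otimes\calB(\pi)$ by \eqref{adj}. Suppose that the $A$-parameter of $\tau$ had a summand $\sigma_i\boxtimes S_d$ with $d\geq2$. Its infinitesimal parameter at $v$ would then be unbounded, whereas that of $\tau_0$ is bounded. This contradicts (A1) and (A3). So the parameter of $\tau$ is generic.
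\end{proof}

\subsection{Proofs of the main theorems}
We first prove Theorem \ref{crit}. At almost every place $v$, the lift factors through $(\calJ(\calE_{\tau,v})\otimes\pi_v)_{G(W)}$. By Propositions \ref{res} (1) and \ref{unr}, each element of $\Theta_\tau(\pi)$ is a Hecke eigenfunction with the Satake parameters of $\phi$. By Lemma \ref{cusp} it is cuspidal, hence square-integrable, and so it lies in $L^2_\phi(\SO_{2n+1})$.

By (A2), it lies in a finite sum of pairwise inequivalent constituents. Thus $\Theta_\tau(\pi)$ is a direct sum of such constituents. It has a nonzero Whittaker coefficient exactly when one of them is $\pi_\phi^\gen$. Proposition \ref{wh} completes the proof.

Theorem \ref{main} follows from Theorem \ref{crit} and Proposition \ref{poin}.

Finally we prove Theorem \ref{finite}. Fix $i$. By Theorem \ref{main}, there are a kernel $K_i$ and a vector $\varphi\in\pi_i$ such that $I_{K_i}(\varphi)$ has a nonzero component in $\pi_{\phi_i}^\gen$. By Jacobson's density theorem, some element of the global Hecke algebra of $H$ sends $\varphi_i$ to $\varphi$ and kills the other $\varphi_{i'}$. Likewise, some element of the Hecke algebra of $\SO(V)$ sends $I_{K_i}(\varphi)$ to $\varphi_i'$. The span of the kernels is stable under both algebras, so we can absorb the two elements into $K_i$. Then $K=\sum_iK_i$ has the required property. \qed

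\section{Relations with Ibukiyama's correspondences}\label{relat}
Let $F=\Q$ and $n=2$, and let $k\geq3$ and $j\geq0$, with $j$ even. Let $\mathcal S$ be one of the spaces
\[
S_{\det^{j+3}\Sym_{2k-6}}(\Sp_4(\Z)),\qquad
S^+_{\det^{k-\frac12}\Sym_j}(\Gamma_0(4),(\tfrac{-1}{\cdot})),\qquad
S^+_{\det^{k-\frac12}\Sym_j}(\Gamma_0(4)).
\]
Taking a fixed component of the adelic lift, we regard its elements as cusp forms on $H(\A)$. Here $H=\SO_5$ for the first space and $H=\Mp_4$ for the other two, with the additive character used in \cite{ishi}. Evaluating at a fixed vector of the lowest $K_\infty$-type, we also regard the elements of $\calA_{k,j}$ as cusp forms on $\SO_5(\A)$.

We recall the following from \cite[\S6]{ishi} and \cite[\S8]{ishi2}.
\begin{itemize}
\item The members of a Hecke eigenbasis of $\mathcal S$ generate pairwise inequivalent cuspidal representations with distinct generic parameters $\phi$. These are unramified at all primes, and $\phi_\infty=\mathcal D_{k+j-\frac32}\oplus\mathcal D_{k-\frac52}$, where $\mathcal D_a$ is induced from the character $z\mapsto(z/|z|)^{2a}$ of $\C^\times$.
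\item For the first two spaces, the parameters that occur are all the cuspidal ones with these local components. For the third, they are all the generic ones with these local components.
\item The space $\calA_{k,j}$ has a basis of eigenforms $\Psi_\phi$ indexed by this last set.
\end{itemize}
The real component of $\pi_\phi^\gen$ is the large discrete series representation, and its finite components are unramified. Hence $\Psi_\phi\in\pi_\phi^\gen$.

\begin{lemma}\label{nogo}
For each such $\phi$ and each quadratic or trivial character $\chi$, we have $L(\frac12,\phi\otimes\chi)=0$. Hence all classical theta lifts of these representations between $\Mp_4$ and a five-dimensional orthogonal group vanish, for every additive character.
\end{lemma}
\begin{proof}
At a prime $p$, the parameter $\phi_p$ is unramified of dimension $4$ and determinant $1$. So the local root number of $\phi\otimes\chi$ is $\chi_p(-1)^2=1$. At the real place, twisting does not change $\phi_\infty$, and the root number is $i^{2k+2j-2}i^{2k-4}=(-1)^{j+1}=-1$. The last assertion follows from the Rallis inner product formula \cite{yam}.
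\end{proof}

\begin{theorem}\label{ibu}
For each of the three spaces $\mathcal S$, there is a finite sum $K$ of twisted theta kernels such that $I_K$ is an injection $\mathcal S\to\calA_{k,j}$ carrying each Hecke eigenform to an eigenform with the same parameter. The kernels come from residual representations of $\SO_{30}(\A)$ for the first space, and of $\Sp_{34}(\A)$ for the other two.

For the third space, $I_K$ is bijective, and gives the second isomorphism of Theorem \ref{old}. For the first two spaces, the operators $I_{K_1}$ and $I_{K_2}$ have the same image. The first isomorphism of Theorem \ref{old} is $I_{K_2}^{-1}\circ I_{K_1}$. Thus a form $F$ of integral weight corresponds to the form $\Phi$ of half-integral weight determined by
\[
\int_{[\SO_5]}K_1(g,h)F(h)\,dh=\int_{[\Sp_4]}K_2(g,h)\Phi(h)\,dh\qquad\text{for all }g\in\SO_5(\A).
\]
\end{theorem}
\begin{proof}
Apply Theorem \ref{finite} to an eigenbasis of $\mathcal S$ and the corresponding forms $\Psi_\phi$. We have $\dim X=5\cdot5+5$ in case $\SO$ and $\dim X=5\cdot6+4$ in case $\Mp$. The statements about the images follow from the lists of parameters recalled above. The isomorphisms of Theorem \ref{old} are defined by matching eigenforms with the same parameter, up to a scalar on each eigenform. We fix these scalars by the choice of the $\Psi_\phi$.
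\end{proof}

The same proof applies to the isomorphisms of \cite{ishi2} for odd $j$, on the complement of the Saito--Kurokawa lifts. In that case too, it needs no hypothesis on the nonvanishing of a theta lift.

\end{document}
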